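# Fixed-support Wasserstein barycenters in almost-linear time, down to inverse-polynomial accuracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fixed-support Wasserstein barycenter problem for $m$ measures on $n$ points has input size $N=mn^2$. The best known first-order algorithm reaches additive error $\varepsilon$ in time $\tilde O(N/\varepsilon)$. We give a randomized algorithm whose running time is $N+\sqrt N/\varepsilon$, up to $n^{o(1)}$ and logarithmic factors. This is optimal, up to those factors, whenever $N^{-1/2}\le\varepsilon\le 1/10$. The main tool is a data structure that answers proximal queries for a dense transport problem in amortized time about $n$, rather than $n^2$. Its answers may be infeasible, but their running average is feasible. We also show that the exact problem with three measures encodes general linear programming.

## 1. Introduction

Let $\Delta_n$ be the probability simplex, with $n\ge2$. We are given measures $u^1,\dots,u^m\in\Delta_n$, cost matrices $C^1,\dots,C^m\in[0,1]^{n\times n}$ and weights $\omega\in\Delta_m$. Put

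$$W_k(p)=\min\{\langle C^k,X\rangle: X\ge0,\ X\mathbf 1=u^k,\ X^\top\mathbf 1=p\},\qquad F(p)=\sum_k\omega_kW_k(p),$$

and $F^*=\min_{p\in\Delta_n}F(p)$. An *$\varepsilon$-solution* is a vector $p\in\Delta_n$ together with feasible plans $X^1,\dots,X^m$ of weighted cost at most $F^*+\varepsilon$.

Lin, Ho, Chen, Cuturi and Jordan [19] studied whether this problem is as easy as optimal transport. They showed that its standard linear program is not a minimum-cost flow problem when $m,n\ge3$, and they gave a new algorithm. The main known bounds are as follows.

| Method | Running time |
|---|---|
| Iterative Bregman projections [3, 18] | $\tilde O(mn^2/\varepsilon^2)$ |
| Accelerated methods [16, 18] | $\tilde O(mn^{5/2}/\varepsilon)$ |
| FastIBP [19] | $\tilde O(mn^{7/3}/\varepsilon^{4/3})$ |
| Dvinskikh and Tiapkin [14], using area convexity [23] | $\tilde O(mn^2/\varepsilon)$ |
| **This paper** | $\hat O(mn^2+n\sqrt m/\varepsilon)$ |

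Here $\tilde O$ hides powers of $\log(mn/\varepsilon)$, and $\hat O$ also hides $n^{o(1)}$. As in the cited work, we count operations on real numbers, including exp and log.

To our knowledge, [14] is the best previous bound that is nearly linear in the input size; see also the account in [25]. Interior-point methods depend only logarithmically on $\varepsilon$, but are polynomially superlinear in the input size. For example, the method of [15] spends $O(mn^3)$ operations per iteration.

### Results

**Theorem 1.** A randomized algorithm computes an $\varepsilon$-solution, with probability at least $1-(mn)^{-10}$, in time
$$\hat O\!\left(mn^2+\frac{n\sqrt m}{\varepsilon}\right).$$

Up to the hidden factors, this improves on [14] by $\min\{1/\varepsilon,\ n\sqrt m\}$. For $m=n$ and $\varepsilon=n^{-3/2}$, for example, the time falls from $n^{4.5}$ to $n^{3+o(1)}$. The first term is necessary.

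**Proposition 2.** Let $n\ge100$. An algorithm that finds a $\frac1{10}$-solution with probability at least $2/3$ on every input must, on some input, read more than $mn^2/100$ cost entries in expectation.

The complexity of the problem is therefore $mn^2$, up to the hidden factors, throughout the range $1/(n\sqrt m)\le\varepsilon\le1/10$. The lower bound uses separate cost matrices and the requirement to output plans. The upper bound also covers a shared cost matrix.

Our last result explains why some dependence on $\varepsilon$ should be expected.

**Theorem 3.** Let $A$ be a $\{0,\pm1\}$ matrix with $d$ columns, at most three nonzeros per column, and no zero row. Suppose each single equation of $Ax=b$ is solvable in $[0,1]^d$. In $O(d)$ operations one can describe a barycenter instance with $m=3$, equal weights, $n=6d$ and costs in $\{0,1\}$, such that:

1. If $Ax=b$ has a solution in $[0,1]^d$, then $F^*=0$.
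2. Every $p\in\Delta_n$ yields, in $O(d)$ operations, an $x\in[0,1]^d$ with $\|Ax-b\|_1\le108\,d\,F(p)$.

Such systems encode general linear programs (Section 5). Unlike the obstruction in [19], this one does not depend on how the barycenter problem is formulated. The reduction follows the pattern of [12, 13, 17]. Theorem 1 is the main contribution.

### Ideas and credit

Section 3 builds a data structure that answers $J$ proximal queries over the dual polytope of one transport problem in total time $\hat O(n^2+nJ)$. It solves each query on samples of about $n$ constraints, in the spirit of Clarkson [11]. The analysis uses a relative of Vaidya's volumetric barrier [24], which the algorithm never computes. Using expanders to sample edges and detect changing slacks comes from van den Brand et al. [7]. A related combination of reweighting and directed cut sampling is used for maximum flow in [27].

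Section 4 shows that $O(\sqrt m\log n/\varepsilon)$ queries suffice in total, over all the measures. It uses a randomized primal-dual method as in [26], with optimistic multiplicative weights [21]. Proximal steps implemented by flow computations also appear in [8], together with area convexity. We replace area convexity by a penalty that a coordinate pays whenever its weight reaches a new maximum. The resulting negative regret is reminiscent of [1].

## 2. Two known tools

**Fact A (minimum-cost flow [6, 9]).** Minimum-cost flow with $M$ arcs and integer data bounded by $U$ can be solved exactly in time $M^{1+o(1)}\log^{O(1)}U$. Optimal integral potentials are shortest-path distances in the residual graph, and can be found in the same expected time [5].

We mostly use the dual form. It minimizes a sum of univariate convex piecewise-linear functions subject to bounds and to constraints $z_a-z_b\le c_{ab}$. All slopes, breakpoints and right-hand sides are integers. There is one arc for each constraint or linear piece.

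A graph has *conductance at least $\phi$* if at least $\phi\min\{\mathrm{vol}(S),\mathrm{vol}(S^c)\}$ edges leave each vertex set $S$. Here vol is the sum of degrees.

**Fact B (dynamic expander decomposition).** There is $\phi=d^{-o(1)}$ with the following property. For an initially empty graph on $d$ vertices under edge insertions and deletions, one can deterministically maintain a partition of the edges into *pieces* such that:

- each piece has conductance at least $\phi$;
- each vertex lies in $\log^{O(1)}d$ pieces;
- between its creation and its destruction, a piece only loses edges.

The amortized time per update, including listing all new pieces, is $d^{o(1)}$.

This is the construction of [4], based on expander pruning [22], run with the deterministic static decomposition of [10].

We use two standard properties of a piece $X$. By Cheeger's inequality, its effective resistances with unit edge weights satisfy

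$$R^X(a,b)\le 2\phi^{-2}\big(1/\deg_Xa+1/\deg_Xb\big).\tag{1}$$

If $\mu$ is a degree-weighted median of a vector $h$ on $X$, then integrating over the level sets of $h$ gives

$$\sum_v\deg_X(v)\,|h_v-\mu|\le\phi^{-1}\sum_{(a,b)\in X}|h_a-h_b|.\tag{2}$$

Throughout, $\langle x,y\rangle_w=\sum_jw_jx_jy_j$, $\|x\|_w^2=\langle x,x\rangle_w$, and $t^+=\max\{t,0\}$.

## 3. An oracle that is feasible on average

Let $(V,E)$ be an orientation of a connected simple graph with $d\ge2$ vertices and $M$ arcs. Each arc has a cost $c_e\in[1,2]$. For $H\subseteq E$, put

$$K_H=\{z\in[-1,1]^V:\ z_a-z_b\le c_e\text{ for all }e=(a,b)\in H\},\qquad K=K_E .$$

Fix an integer $U\ge d$ and let $L=\log U$. In this section $\hat O$ hides $d^{o(1)}L^{O(1)}$.

A *query* is a function $Q(z)=\text{const}+\langle\beta,z\rangle+\|z\|_\alpha^2$ with $|\beta_v|\le2$ and $0\le\alpha_v\le1$. A *response* to $Q$ is a point $y\in[-1,1]^V$ such that

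$$Q(y)+\|z-y\|_\alpha^2\le Q(z)+1/U\qquad\text{for all }z\in K.\tag{3}$$

A minimizer of $Q$ over $K$ is a response, but a response need not lie in $K$. The responses to a fixed query form a convex set.

**Theorem 4.** There is a randomized data structure that answers up to $U$ adaptively chosen queries with points $y_1,y_2,\dots$, such that always:

- **(a)** $y_t$ is a response to the $t$-th query;
- **(b)** $(y_1+\dots+y_t)/(t+1/U)\in K$ for every $t$.

If it receives $J$ queries, its expected total time is $\hat O(d^2+d\,\mathbb EJ)$.

### 3.1 Sparse subproblems

**Lemma 5.** Given $Q$ and $H$, a response lying in $K_H$ can be computed in expected time $\hat O(|H|+d)$.

*Proof.* Let $\zeta=U^{-O(1)}$ be a sufficiently small power of $1/2$. Round the costs down to multiples of $\zeta$. The resulting set $K'$ satisfies $(1-\zeta)K_H\subseteq K'\subseteq K_H$. Hence the minimum of $Q$ changes by $O(d\zeta)$. Let $z^*$ minimize $Q$ over $K'$.

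Let $\psi$ be the piecewise-linear interpolant of $t^2$ at $0,\pm\zeta,\pm2\zeta,\pm4\zeta,\dots,\pm2$. It has $O(L)$ pieces and satisfies $t^2\le\psi(t)\le2t^2+\zeta^2$ on $[-2,2]$. Given $z\in K'\cap\zeta\mathbb Z^V$, consider minimizing

$$R(h)=\langle\nabla Q(z),h\rangle+\sum_v\alpha_v\psi(h_v)\qquad\text{subject to }z+h\in K'.$$

Rounding the slopes down to multiples of $\zeta$ preserves convexity and changes $R$ by $O(d\zeta)$. After scaling, Fact A gives a minimizer $h\in\zeta\mathbb Z^V$ of the rounded problem. Then

$$Q(z+h)-Q(z)\le R(h)\le R\big(\tfrac{z^*-z}2\big)+O(d\zeta)\le\tfrac12\big(Q(z^*)-Q(z)\big)+O(d\zeta).$$

Starting from $0$, we reach in $O(L)$ steps a point $y\in K_H$ with $Q(y)\le Q(y^*)+O(d\zeta)$, where $y^*$ minimizes $Q$ over $K_H$.

Optimality of $y^*$ gives $Q(y^*)+\|z-y^*\|_\alpha^2\le Q(z)$ for all $z\in K_H$. In particular, $\|y-y^*\|_\alpha^2=O(d\zeta)$. The box has diameter at most $2\sqrt d$ in this seminorm, and $K\subseteq K_H$. So $y$ satisfies (3) with error $O(d\sqrt\zeta)\le1/U$. ∎

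### 3.2 The data structure

Set
$$q=\lceil\log_2(4d^4)\rceil,\qquad\gamma=1/q\le1/6,\qquad\kappa=C_0L,\qquad\kappa'=162\kappa/\phi^2,$$
where $C_0$ is a large absolute constant.

We maintain a point $x$, initially $0$, and a weight $\Lambda$, initially $1/U$. The *slack* of $e=(a,b)$ is $s_e=c_e-x_a+x_b\le4$.

Updating all slacks in every round would be too slow. Instead, each arc stores a *label* $\tilde s_e$, initially $c_e$. We will keep the invariant

$$s_e>0\quad\text{and}\quad|\log(s_e/\tilde s_e)|\le\gamma.\tag{4}$$

The *bucket* $E_j$ consists of the arcs with $j\gamma\le\log\tilde s_e<(j+1)\gamma$. We apply Fact B to each bucket, ignoring orientations. For a piece $X$ of $E_j$, put $s_X=\exp(j\gamma)$. By (4),

$$\tfrac12\le\exp(-\gamma)\le s_e/s_X\le\exp(2\gamma)\le2\qquad(e\in X).\tag{5}$$

Each pair $(X,v)$, where $v$ is a vertex of $X$, has a counter. It is zero when $X$ is created.

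The $t$-th query is processed in *rounds*, until $\Lambda=t+1/U$. A round has four steps.

1. **Sample.** For each pair $(X,v)$, select each arc of $X$ at $v$ with probability $\min\{1,\kappa'/\deg_Xv\}$. For each bucket $E_j$, select each of its arcs with probability $\min\{1,\kappa'd/|E_j|\}$. All choices are independent. Let $H$ be the set of selected arcs.

2. **Solve.** Compute a response $z\in K_H$ by Lemma 5. Put $h=z-x$.

3. **Move.** For each piece $X$, let $\mu_X$ be a degree-weighted median of $h$ attained at a vertex of $X$. Put $\pi_{X,v}=|h_v-\mu_X|/s_X$ and $\Pi=\max_{X,v}\pi_{X,v}$. Let
$$\bar\theta=1-\frac{\Lambda}{t+1/U},\qquad\theta=\min\Big\{\bar\theta,\ \frac{\gamma}{64\Pi}\Big\},$$
with $\theta=\bar\theta$ if $\Pi=0$. Replace $x$ by $x+\theta h$ and $\Lambda$ by $\Lambda/(1-\theta)$. Give $z$ a weight equal to the increase in $\Lambda$. Call the round *short* if $\theta<\bar\theta$.

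4. **Refresh.** Add $\theta\pi_{X,v}$ to each counter. If a counter exceeds $\gamma/16$, reset it to zero and queue the arcs of $X$ at $v$. Then *inspect* each queued arc: compute $s_e$, and if $|\log(s_e/\tilde s_e)|>\gamma/2$, set $\tilde s_e=s_e$ and move $e$ to its new bucket. Whenever a piece is created, queue its arcs too. Continue until the queue is empty.

Step 4 terminates because each arc is relabeled at most once per round.

The weights assigned during one query sum to $1$. The answer $y_t$ is the corresponding convex combination of the points $z$, so (a) holds. Also, $\Lambda x$ always equals the weighted sum of all points $z$ so far. Thus (b) follows from (4). Since $\theta\le-\log(1-\theta)$, we also have

$$\sum_{\text{rounds}}\theta\le\log(U^2+1)=O(L).\tag{6}$$

*Proof of (4).* For $e=(a,b)$, define $\rho_e=(h_a-h_b)/s_e$, using the slacks at the start of the round. Step 3 multiplies $s_e$ by $1-\theta\rho_e$. For $e\in X$, (5) gives

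$$\theta|\rho_e|\le2\theta(\pi_{X,a}+\pi_{X,b})\le\gamma/16.\tag{7}$$

So $s_e$ stays positive, and $\log s_e$ changes by at most $2\theta|\rho_e|\le4\theta(\pi_{X,a}+\pi_{X,b})$.

Consider $e\in X$ at the end of a round, and count initialization as an inspection. The last inspection of $e$ came no earlier than the creation of $X$ and the last resets of its two counters. Both counters are at most $\gamma/16$. Hence $\log s_e$ has moved by at most $\gamma/2$ since that inspection. The inspection left an error of at most $\gamma/2$, which proves (4). ∎

It remains to bound the running time.

### 3.3 What the sample guarantees

Fix the state at the start of a round. For the analysis only, let $\mathcal T$ be a random spanning tree, drawn with probability proportional to $\prod_{e\in\mathcal T}s_e^{-q}$. Define

$$\sigma_e=\Pr[e\in\mathcal T],\qquad\tau_e=\sigma_e+\frac dM+\frac{d\,s_e^{-1}}{\sum_{e'}s_{e'}^{-1}}.$$

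Then $\sum_e\tau_e\le3d$. By Kirchhoff's theorem, $\sigma_e=s_e^{-q}R_e$, where $R_e$ is the effective resistance across $e$ for edge weights $s^{-q}$.

By (5), the edge weights within a piece differ by a factor of at most $\exp(3)$. For $e=(a,b)\in X\subseteq E_j$, Rayleigh monotonicity and (1) therefore give

$$\tau_e\le\frac{81}{\phi^2\min\{\deg_Xa,\deg_Xb\}}+\frac{3d}{|E_j|}.$$

So the arcs belong to $H$ independently, each with probability at least $\min\{1,\kappa\tau_e\}$.

Call a spanning tree *good* if, for every arc $e$, all arcs on the tree path between the ends of $e$ have slack at most $2s_e$.

**Lemma 6.** $\mathcal T$ is good with probability at least $3/4$.

*Proof.* Fix $e,e'$ with $s_{e'}>2s_e$. Consider the trees in which $e'$ lies on the path between the ends of $e$. Exchanging $e'$ for $e$ is injective on these trees and multiplies their weights by more than $2^q$. Their total probability is thus at most $2^{-q}$. There are at most $d^4$ pairs $e,e'$. ∎

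The constraint of arc $e$ at the point $x+h$ reads $\rho_e\le1$. The next lemma says that, up to an additive $O(d)$, any direction satisfying the sampled constraints increases slacks much more than it decreases them.

**Lemma 7.** With probability at least $1-U^{-10}$, every $h\in\mathbb R^V$ with $\rho_e\le1$ for all $e\in H$ satisfies

$$\sum_e\tau_e\rho_e^+\le24d+\frac18\sum_e\tau_e|\rho_e|.\tag{8}$$

*Proof.* Enlarging $H$ only helps, so assume the inclusion probabilities are exactly $P_e=\min\{1,\kappa\tau_e\}$. Put $\tilde\tau_e=\mathbf 1[e\in H]\,\tau_e/P_e$. Each $\tilde\tau_e$ is either deterministic or takes values in $\{0,1/\kappa\}$. For every fixed $D\subseteq E$, Chernoff bounds give

$$\Pr[\tilde\tau(D)<\tau(D)/2]\le\exp(-\kappa\tau(D)/8),\qquad\Pr[\tilde\tau(E)>6d]\le\exp(-\kappa d).\tag{9}$$

*A fixed good tree.* Fix a good tree $\mathcal T_0$. For each integer $i$, let

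$$D_i=\{e:2^{i-1}<s_e\le2^i\},\qquad\mathcal F_i=\{e\in\mathcal T_0:s_e\le2^{i+1}\}.$$

The ends of every arc in $D_i$ are connected in the forest $\mathcal F_i$. For $S\subseteq V$, let $D_i(S)$ be the set of arcs of $D_i$ directed from $S$ to its complement. Let $r_i(S)$ be the number of arcs of $\mathcal F_i$ with exactly one end in $S$.

The set $D_i(S)$ is determined by these $r_i(S)$ forest arcs and by which end of each lies in $S$. Indeed, this information determines $S$ on each component of $\mathcal F_i$ that is cut, and the other components contribute no arcs. So at most $(2d)^r$ different sets $D_i(S)$ have $r_i(S)=r$. If $r=0$, the set is empty.

We claim that, for all $i$ and $S$,

$$\tau(D_i(S))\le2\tilde\tau(D_i(S))+r_i(S)/128.\tag{10}$$

A violation by a set $D=D_i(S)$ with $r_i(S)=r$ requires both $\tau(D)>r/128$ and $\tilde\tau(D)<\tau(D)/2$. At most $M$ of the sets $D_i$ are nonempty. By (9), the probability that (10) fails somewhere, or that $\tilde\tau(E)>6d$, is at most

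$$M\sum_{r\ge1}\big(2d\exp(-\kappa/1024)\big)^r+\exp(-\kappa d)\le U^{-10}/4.$$

Suppose neither failure occurs. Integrating (10) over the level sets $S=\{v:h_v>\xi\}$ gives

$$\sum_{D_i}\tau_e(h_a-h_b)^+\le2\sum_{D_i}\tilde\tau_e(h_a-h_b)^++\frac1{128}\sum_{\mathcal F_i}|h_a-h_b|.$$

Divide by $2^{i-1}$ and sum over $i$. For a tree arc $e$, we have $\sum_{i:\,2^{i+1}\ge s_e}2^{1-i}\le8/s_e$. Therefore every $h$ with $\rho_e\le1$ on $H$ satisfies

$$\sum_e\tau_e\rho_e^+\le4\sum_e\tilde\tau_e\rho_e^++\frac1{16}\sum_{e\in\mathcal T_0}|\rho_e|\le24d+\frac1{16}\sum_{e\in\mathcal T_0}|\rho_e|.\tag{11}$$

*Averaging over trees.* By Fubini's theorem and Markov's inequality, with probability at least $1-U^{-10}$ over $H$, the good trees for which a failure occurs have total probability at most $1/4$. By Lemma 6, (11) then holds, for all such $h$, on a family of trees of probability at least $1/2$.

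Given $h$, some tree $\mathcal T_0$ in this family satisfies
$$\sum_{e\in\mathcal T_0}|\rho_e|\le2\,\mathbb E\sum_{e\in\mathcal T}|\rho_e|=2\sum_e\sigma_e|\rho_e|\le2\sum_e\tau_e|\rho_e|.$$
Substituting this into (11) proves (8). ∎

### 3.4 The running time

Call a round *successful* if its direction $h$ satisfies (8). Consider first an initial sequence of successful rounds. Define

$$\Psi(x)=\frac1q\log\sum_{\mathcal T}\prod_{e\in\mathcal T}\Big(\frac4{s_e}\Big)^q+\frac dM\sum_e\log\frac4{s_e}+d\log\sum_e\frac4{s_e}.$$

All three terms are nonnegative, $\Psi(0)=O(dL)$, and $\partial\Psi/\partial\log s_e=-\tau_e$.

In a given round, put $\Gamma=\sum_e\tau_e|\rho_e|$ and $P=\sum_e\tau_e\rho_e^+$. Let $\tau_e(\vartheta)$ be the value of $\tau_e$ at $x+\vartheta h$, for $0\le\vartheta\le\theta$.

By (7), each $\log s_e$ moves by at most $\gamma/8$ along this segment. The edge weights $s_e^{-q}$, and hence the effective resistances, change by factors of at most $\exp(1/8)$. It follows that $\tau_e(\vartheta)/(1-\vartheta\rho_e)$ lies in $[\tau_e/2,\,2\tau_e]$. By (8),

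$$\frac{d}{d\vartheta}\Psi(x+\vartheta h)=\sum_e\frac{\tau_e(\vartheta)\rho_e}{1-\vartheta\rho_e}\le2P-\frac{\Gamma-P}2\le60d-\frac3{16}\Gamma.$$

Integrating, summing over rounds and using (6), we obtain

$$\Psi(x)+\frac3{16}\sum_{\text{rounds}}\theta\,\Gamma=O(dL).\tag{12}$$

This bounds each part of the work.

**Buckets.** The third term of $\Psi$ gives $s_e\ge\exp(-O(L))$. Labels are earlier slacks, so only $O(L/\gamma)=O(L^2)$ buckets are ever used.

**Short rounds.** Choose $(X,v)$ with $\pi_{X,v}=\Pi$, and a vertex $v'$ of $X$ with $h_{v'}=\mu_X$. The piece $X$ is connected and its slacks are at most $2s_X$. So every good tree joins $v$ to $v'$ by arcs of slack at most $4s_X$. Every good tree therefore has $\sum_{e\in\mathcal T}|\rho_e|\ge\Pi/4$. By Lemma 6,
$$\Gamma\ge\sum_e\sigma_e|\rho_e|\ge3\Pi/16.$$
In a short round $\theta\Pi=\gamma/64$, so $\theta\Gamma\ge3\gamma/1024$. By (12), there are $O(dL^2)$ short rounds. Every other round finishes a query.

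**Relabelings.** Since $\tau_e\ge d/M$, (12) gives

$$\sum_{\text{rounds}}\theta\sum_e|\rho_e|=O(ML).\tag{13}$$

Each relabeling requires $\log s_e$ to have moved by more than $\gamma/2$ since the label was last set. So there are $O(ML^2)$ relabelings. By Fact B, maintaining the pieces and inspecting new ones costs $\hat O(M)$ in total.

**Inspections caused by counters.** A reset of $(X,v)$ causes $\deg_X(v)$ inspections. This degree never increases during the life of $X$. By (2), (5) and (13), the total number of these inspections is at most

$$\frac{16}\gamma\sum_{\text{rounds}}\theta\sum_{X,v}\deg_X(v)\,\pi_{X,v}\le\frac{32}{\gamma\phi}\sum_{\text{rounds}}\theta\sum_e|\rho_e|=\hat O(M).$$

**The rest of a round.** There are $\hat O(d)$ pairs $(X,v)$, and $\mathbb E|H|=\hat O(d)$. Store buckets and adjacency lists in balanced search trees, and sample by skipping geometrically distributed numbers of entries. Steps 1–3 and the counter updates then take expected time $\hat O(d)$ per round.

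The total is $\hat O(M+d(J+d))=\hat O(d^2+dJ)$.

Finally, we handle unsuccessful rounds. The data structure monitors the four bounds above, on buckets, short rounds, relabelings and inspections. If one is about to be exceeded, it discards the labels and uses $H=E$ and $\theta=\bar\theta$ from then on. All later points $z$ lie in $K$, so (a) and (b) still hold.

This switch can happen only after an unsuccessful round. At most $U+O(dL^2)=O(U^2)$ rounds precede it, so by Lemma 7 it has probability $O(U^{-8})$. Its cost is $\hat O(Ud^2)$, which is negligible in expectation. Every round uses a fresh sample, so the argument applies to adaptive queries. This proves Theorem 4. ∎

## 4. Computing the barycenter

### 4.1 Normalization

Replace measure $k$ by $n_k=\lceil m\omega_k\rceil$ copies, each with costs $1+(m\omega_k/n_k)C^k_{ij}\in[1,2]$. There are $m'\in[m,2m]$ copies in total. With equal weights, their objective is $1+(m/m')F$.

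So, at the price of a factor $2$ in the error, we may assume that $\omega_k=1/m$ and that all costs $c^k_{ij}$ lie in $[1,2]$. For $z=(f,g)$, let

$$\ell_k(p,z)=\langle u^k,f\rangle+\langle p,g\rangle,\qquad K^k=\{(f,g)\in[-1,1]^{2n}:f_i+g_j\le c^k_{ij}\}.$$

By linear programming duality,

$$W_k(p)=\max_{z\in K^k}\ell_k(p,z).\tag{14}$$

To see that the box loses nothing, start from any optimal dual pair. Replace $g_j$ by $\min_i(c^k_{ij}-f_i)$, so that the entries of $g$ differ by at most $1$. Shift $f$ and $g$ in opposite directions to make $\max_jg_j=1$. Then replace $f_i$ by $\min_j(c^k_{ij}-g_j)\in[0,1]$.

In the variables $(f,-g)$, the set $K^k$ has the form of Section 3, with $d=2n$. Given an iteration count $T$, we create one oracle from Theorem 4 for each $k$, with $U=T+2m+2n$.

### 4.2 The algorithm

Set $\eta=1/(20\sqrt m)$ and $\lambda=8\eta$. Start with $g_{k,1}=0$ for all $k$, and $r_1=w_0=\mathbf 1/n$. Maintain $G_t=\frac1m\sum_kg_{k,t}$. Vector operations below are coordinatewise, and $\propto$ means normalization to $\Delta_n$.

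For $t=1,\dots,T$:

1. Put
$$p_t\propto r_t\exp(-\eta G_t),\qquad w_t=\max\{w_{t-1},p_t\},\qquad b_t=\frac{w_t-w_{t-1}}{4w_t}.$$
2. Choose $k=k_t$ uniformly at random. Send oracle $k$ the query
$$Q(f,g)=-\ell_k(p_t,(f,g))+\tfrac\lambda2\|g-g_{k,t}\|_{w_t}^2.$$
Let $(\hat f,\hat g)$ be its answer. Put $\delta_t=\hat g-g_{k,t}$ and $g_{k,t+1}=\hat g$. Leave the other stored vectors unchanged.
3. Put $r_{t+1}\propto p_t\exp(-\eta\delta_t-b_t)$.

Output $\bar p=\frac1T\sum_tp_t$.

The queries satisfy the coefficient bounds of Section 3, because $\lambda\le1$ and $w_t\le1$. Outside the oracle, an iteration takes $O(n)$ operations.

**Proposition 8.** $\mathbb EF(\bar p)-F^*\le32\sqrt m\,(\log n)/T$.

*Proof.* Give every oracle fresh random bits at each time $t$. Let $\hat z_{k,t}=(\hat f_{k,t},\hat g_{k,t})$ be the answer that oracle $k$ would return if chosen. Conditional on the past and on all these answers, $k_t$ is uniform. Write

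$$\delta_{k,t}=\hat g_{k,t}-g_{k,t},\qquad I_{k,t}=\mathbf 1[k_t=k],\qquad B=\|w_T\|_1,\qquad D=\sum_t\|\delta_t\|_{w_t}^2.$$

Fix a minimizer $p^*$ of $F$. Let $z_k^*=(f_k^*,g_k^*)$ attain (14) at $\bar p$; this point is random. Then $T(F(\bar p)-F^*)=S_1+S_2+S_3$, where

$$\begin{aligned}
S_1&=\frac1m\sum_{t,k}\big[\ell_k(p_t,z_k^*)-\ell_k(p_t,\hat z_{k,t})\big],\\
S_2&=\frac1m\sum_{t,k}\langle p_t-p^*,\hat g_{k,t}\rangle,\\
S_3&=\frac1m\sum_{t,k}\big[\ell_k(p^*,\hat z_{k,t})-W_k(p^*)\big].
\end{aligned}$$

**The term $S_1$.** Expanding the squares in (3) gives

$$\ell_k(p_t,z_k^*)-\ell_k(p_t,\hat z_{k,t})\le\lambda\langle\delta_{k,t},\,g_k^*-\hat g_{k,t}\rangle_{w_t}+1/U.\tag{15}$$

The weights $w_t$ are nondecreasing. So, for any $y,y_1,y_2,\ldots\in[-1,1]^n$, summation by parts gives

$$\sum_t\big(\|y-y_t\|_{w_t}^2-\|y-y_{t+1}\|_{w_t}^2\big)\le4B.\tag{16}$$

Split $\delta_{k,t}/m=I_{k,t}\delta_{k,t}+\nu_{k,t}$, where $\nu_{k,t}=(1/m-I_{k,t})\delta_{k,t}$. For the first part,

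$$2I_{k,t}\langle\delta_{k,t},g_k^*-\hat g_{k,t}\rangle_{w_t}=\|g_k^*-g_{k,t}\|_{w_t}^2-\|g_k^*-g_{k,t+1}\|_{w_t}^2-I_{k,t}\|\delta_t\|_{w_t}^2.$$

By (16), the first part contributes at most $2mB-D/2$ when summed over $t$ and $k$.

For the second part, we use an auxiliary sequence as in [20]. Let $y_{k,1}=0$, and let $y_{k,t+1}$ be $y_{k,t}+\nu_{k,t}/2$ clipped to $[-1,1]^n$. Clipping does not increase any coordinate's distance to $g_k^*$. Hence (16) gives

$$\sum_t\langle\nu_{k,t},\,g_k^*-y_{k,t}\rangle_{w_t}\le4B+\frac14\sum_t\|\nu_{k,t}\|_{w_t}^2.$$

The remaining terms $\langle\nu_{k,t},y_{k,t}-\hat g_{k,t}\rangle_{w_t}$ have mean zero. The conditional variance of $I_{k,t}$ is at most $1/m$, so $\mathbb E\sum_{t,k}\|\nu_{k,t}\|_{w_t}^2\le\mathbb ED$. The second part therefore contributes at most $4m\,\mathbb EB+\mathbb ED/4$ in expectation. With (15), this gives

$$\mathbb ES_1\le\lambda\big(6m\,\mathbb EB-\tfrac14\mathbb ED\big)+T/U.\tag{17}$$

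**The term $S_2$.** The conditional mean of $G_t+\delta_t$ is $\frac1m\sum_k\hat g_{k,t}$. Thus
$$\mathbb ES_2=\mathbb E\sum_t\langle p_t-p^*,G_t+\delta_t\rangle.$$

Put $a_t=\eta\delta_t+b_t$, whose entries lie in $[-1,1]$. Let $Z_t'$ and $Z_t$ be the normalizing sums in steps 1 and 3. Nonnegativity of $\mathrm{KL}(p_t\|r_t)$ and the bound $\exp(-a)\le1-a+a^2$ give, respectively,

$$\log Z_t'\le-\eta\langle p_t,G_t\rangle,\qquad\log Z_t\le-\langle p_t,a_t\rangle+\langle p_t,a_t^2\rangle.$$

We have $\log r_{t+1}-\log r_t=-\eta G_t-a_t-\log(Z_tZ_t')\mathbf 1$. Take the inner product with $p^*$ and sum over $t$. The left side totals at most $\log n$, so

$$\sum_t\langle p_t-p^*,\ \eta(G_t+\delta_t)+b_t\rangle\le\log n+\sum_t\langle p_t,a_t^2\rangle.\tag{18}$$

Since $p_t\le w_t$ and $0\le b_t\le1/4$,
$$\langle p_t,a_t^2\rangle\le2\eta^2\|\delta_t\|_{w_t}^2+\tfrac12\langle p_t,b_t\rangle.$$

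A coordinate of $b_t$ is positive only where $w_t=p_t$. Therefore
$$\sum_t\langle p_t,b_t\rangle=\frac{B-1}4.$$
On the other hand, each coordinate $j$ satisfies
$$\sum_tb_{t,j}\le\frac14\log\frac{w_{T,j}}{w_{0,j}}\le\frac14\log n,$$
so $\sum_t\langle p^*,b_t\rangle\le\frac14\log n$. Substituting these bounds into (18) yields

$$\mathbb ES_2\le\frac1\eta\Big(\frac54\log n+\frac18-\frac{\mathbb EB}8\Big)+2\eta\,\mathbb ED.\tag{19}$$

**The term $S_3$.** Since $p^*$ is fixed, replacing the coefficient $1/m$ by $I_{k,t}$ does not change the expectation. Suppose oracle $k$ receives $J_k$ queries. The function $\ell_k(p^*,\cdot)$ is linear, so Theorem 4(b) and (14) give
$$\sum_tI_{k,t}\,\ell_k(p^*,\hat z_{k,t})\le(J_k+1/U)\,W_k(p^*).$$
As $W_k\le2$, we get

$$\mathbb ES_3\le2m/U.\tag{20}$$

**Conclusion.** Add (17), (19) and (20). The coefficient of $\mathbb ED$ is $2\eta-\lambda/4=0$. The coefficient of $\mathbb EB$ is $6m\lambda-1/(8\eta)=-\sqrt m/10<0$. What remains is at most
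$$25\sqrt m\log n+2.5\sqrt m+1\le32\sqrt m\log n.\qquad∎$$

### 4.3 Proof of Theorem 1

Run the algorithm on the normalized instance with $T=\lceil512\sqrt m\,(\log n)/\varepsilon\rceil$. The expected error of $\bar p$ in the original instance is at most $\varepsilon/8$. By Markov's inequality, the error is at most $\varepsilon/2$ with probability at least $3/4$.

The oracles receive $T$ queries in total. By Theorem 4, the expected time is
$$\hat O(mn^2+nT)=\hat O(mn^2+n\sqrt m/\varepsilon).$$

Next, compute a plan from each $u^k$ to $\bar p$ whose cost is within $\varepsilon/2$ of optimal. To do so, approximate the costs and both probability vectors on a grid of mesh $\Theta(\varepsilon/n)$, with a small enough constant. Solve the rounded transport problem by Fact A. Then restore the exact marginals by the rounding procedure of [2], which takes $O(n^2)$ time and changes a plan in $\ell_1$ by at most twice its total marginal error. The same procedure shows that rounding the marginals changes the optimal value by only a small multiple of $\varepsilon$. All plans together cost $\hat O(mn^2)$.

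Stop a run if it exceeds four times the bound on its expected time. Each run then produces an $\varepsilon$-solution with probability at least $1/2$. Make $O(\log(mn))$ independent runs and keep the cheapest solution. ∎

## 5. Limits

### Proof of Proposition 2

Take uniform measures and equal weights. In each row of each cost matrix, put one zero at an independent uniform position, and ones elsewhere. For uniform $p$, the value $W_k(p)$ is the fraction of columns of $C^k$ that contain no zero. So $\mathbb EF^*\le(1-1/n)^n<0.37$.

Replace any infeasible output of the algorithm by a fixed feasible one. Its expected cost is then at most $\frac23(0.37+0.1)+\frac13<0.65$.

For each row of each output plan, draw a column with probability proportional to that row's entries. The expected cost equals the average, over rows, of the probability that the drawn cost entry is $1$. Count this draw as one more read of the row.

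The first $\lfloor n/8\rfloor$ reads of a row find its zero with probability at most $1/8$. If the algorithm makes $Y$ reads in that row, Markov's inequality shows that the draw hits the zero with probability at most $1/8+8(\mathbb EY+1)/n$.

Suppose the expected total number of reads is at most $mn^2/100$. Averaging over the $mn$ rows, the expected cost is at least $1-1/8-0.08-0.08>0.7$. This is a contradiction. ∎

### Proof of Theorem 3

For each variable $v$, create six support points $(v,1),\dots,(v,6)$. Odd points represent $x_v$, and even points represent $1-x_v$. We define three partitions of the support and give each cell a demand.

- Partition 1 has the cells $\{1,2\},\{3,4\},\{5,6\}$ for each $v$, each with demand $1$.
- Partition 2 has the cells $\{2,3\},\{4,5\},\{6,1\}$ for each $v$, each with demand $1$.
- Partition 3 has a cell for each row $i$ of $A$. If the $t$-th nonzero of column $v$ lies in row $i$, this cell contains $(v,2t-1)$ when the entry is $+1$, and $(v,2t)$ when it is $-1$. Its demand is $\beta_i=b_i+|\{v:A_{iv}=-1\}|$. One last cell contains all unused points and has demand $3d-\sum_i\beta_i$.

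By hypothesis, $\beta_i$ lies between $0$ and the number of nonzeros in row $i$. So all demands are nonnegative, and they sum to $3d$ in each partition.

Measure $k$ has one atom for each cell of partition $k$, with mass equal to the demand divided by $3d$. Pad it to $n=6d$ atoms with empty cells of zero demand. The cost from an atom to a point is $0$ if the point lies in the atom's cell, and $1$ otherwise.

Given $p$, put $y=3d\,p$. Let $\mathcal E_k$ be the sum, over the cells of partition $k$, of the absolute difference between the cell's $y$-mass and its demand. The value $W_k(p)$ is the total variation distance between $u^k$ and the cell masses of $p$. Hence

$$F(p)=\frac{\mathcal E_1+\mathcal E_2+\mathcal E_3}{18d}.$$

A solution $x$ gives a vector $y$ that meets every demand. This proves part 1.

For part 2, set $x_v=\min\{1,y_{v,1}\}$. Let $\xi_v$ be the total error of the six cells of $v$ in partitions 1 and 2. Then $|x_v-y_{v,1}|\le\xi_v$. Walking around the six-cycle shows that each $y_{v,t}$ is within $2\xi_v$ of its intended value, $x_v$ or $1-x_v$. Each variable occurs in at most three rows, so

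$$\|Ax-b\|_1\le\mathcal E_3+6(\mathcal E_1+\mathcal E_2)\le108\,d\,F(p).\qquad∎$$

Adding $1$ to every cost makes the costs distances in a metric space, with distinct points at distance $1$ or $2$. So the reduction also applies to metric costs.

### Consequences

Consider a feasibility problem $Ax=b$, $x\ge0$, with $A$ integral and a known bound on some solution, if one exists. General linear programming reduces to this by duality. Three steps bring it to the form of Theorem 3.

1. For each nonzero coefficient of a variable $x_v$, introduce variables $y_0=x_v$, $y_i'=y_i$ and $y_{i+1}=y_i+y_i'$. Use the coefficient's binary expansion to replace its term by a signed sum of the $y_i$.
2. Replace each variable by a chain of equal copies, one per occurrence. Each copy now appears in at most three equations.
3. Divide the right-hand side by a common upper bound on the variables.

The number $d$ of variables is linear in the total bit length of the nonzero entries of $A$.

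An exact $n^{2+o(1)}$-time algorithm for three measures would therefore solve sparse linear programs of size $d$, with polynomially bounded data and solutions, in time $d^{2+o(1)}$. Such a running time is available for optimal transport by Fact A. We know of no such result for sparse linear programming.

Likewise, a bound $\hat O(n^2+n/\varepsilon^{1-c})$ for three measures would find points of residual $O(\varepsilon d)$ for the feasible systems of Theorem 3 in time $\hat O(d^2+d/\varepsilon^{1-c})$. For $\varepsilon$ polynomially smaller than $1/d$, this would beat the $O(d/\varepsilon)$ bound of accelerated gradient descent. Both statements are reductions, and neither is an unconditional lower bound.

## 6. Open questions

Our algorithm relies on almost-linear-time minimum-cost flow, and we make no claim about its practical speed. It remains open whether a practical or deterministic method attains the same bound. We also do not know whether the term $n\sqrt m/\varepsilon$ can be improved when $m$ is much larger than $n$.
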